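\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\def\pf{\noindent{\bf Proof:} }
\def\qed{\hfill$\square$\medskip}
\def\Spec{\textup{Spec}}
\def\Spf{\textup{Spf}}
\def\Frac{\textup{Frac}}
\def\Ext{\textup{Ext}}
\def\Ainf{A_{\textup{inf}}}
\def\E{\mathcal E}
\def\X{\mathfrak X}

\begin{document}
\title{Purity up to blow up for prismatic $F$-crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf ABSTRACT.} Let $X$ be a smooth, quasi-compact and quasi-separated rigid space over a $p$-adic field with perfect residue field. We prove that a $\mathbb Z_p$-local system on $X$ is crystalline at all classical points if and only if it comes from a prismatic $F$-crystal in vector bundles on some formal model of $X$. In the limit over all models this is an equivalence of categories. There is no hypothesis on $p$, on the ramification, on the Hodge--Tate weights, or on the reduction of $X$. For a point this is the theorem of Bhatt--Scholze. In higher dimension the earlier results need a regular model and give only reflexive crystals, as purity fails already for Barsotti--Tate groups. As applications, we get that purity holds in all weights over every regular base after an admissible blow up, and we construct prismatic torsors under parahoric group schemes.

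\section{Introduction}\label{S1}

Let $p$ be a prime. Let $K$ be a complete discretely valued field of characteristic $0$, with ring of integers $O$, uniformizer $\pi$, and perfect residue field $k$ of characteristic $p$. Let $X$ be a smooth, quasi-compact and quasi-separated rigid space over $K$, viewed as an adic space. A {\it model} of $X$ is a flat formal $O$-scheme of finite type with generic fiber $X$. Any two models have a common admissible blow up.

By an {\it $F$-crystal} on a $p$-adic formal scheme we always mean a prismatic $F$-crystal in vector bundles, as in \cite{BS2}. It assigns a finite projective $B$-module $\E(B)$ to each bounded prism $(B,I)$ over the formal scheme, compatibly with base change, and it carries an isomorphism $\varphi^*\E[1/I]\to\E[1/I]$. An {\it analytic $F$-crystal} is defined in the same way, using vector bundles over the {\it punctured spectrum} $\Spec(B)\setminus V(p,I)$, see \cite{GR}. Both have an \'etale realization, which is a $\mathbb Z_p$-local system on the generic fiber. A local system is called {\it pointwise crystalline} if its restriction to each classical point is a crystalline representation.

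Bhatt and Scholze proved that $F$-crystals on $\Spf(O)$ are the same as lattices in crystalline representations. In higher dimension there are two obstacles to such a statement.

The first one is the failure of purity. By Vasiu--Zink \cite{VZ} and Gabber--Vasiu \cite{GV}, Barsotti--Tate groups over a regular scheme extend across codimension $2$ when the ramification is small. This fails even over the affine line over $O$ when the absolute ramification index is at least $p$. Accordingly, on a smooth model the crystalline local systems correspond only to analytic $F$-crystals (Du--Liu--Moon--Shimizu \cite{DLMS1} and Guo--Reinecke \cite{GR}). A Barsotti--Tate group given outside codimension $2$ extends exactly when its crystal is locally free (\cite{G}, Cor. F). So local freeness is the form that the purity problem takes in arbitrary weights.

The second obstacle is that $X$ is not known to have a regular model. Guo and Yang \cite{GY} showed that on a smooth model pointwise crystalline local systems are crystalline. Guo \cite{G} extended this to regular models, on which he attaches a reflexive crystal to each such local system. To our knowledge this is the most general result so far.

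We show that both obstacles disappear if one lets the model vary.

\begin{thm}\label{T1}
The following two properties hold:

\medskip
{\bf (a)} A $\mathbb Z_p$-local system on $X$ is pointwise crystalline if and only if it is the \'etale realization of an $F$-crystal on some model of $X$.

\smallskip
{\bf (b)} Let $\E$ and $\E'$ be $F$-crystals on a model $\X$ of $X$. Each homomorphism between their \'etale realizations comes from a morphism $\E\to\E'$ over an admissible blow up of $\X$. Two such morphisms become equal on a further admissible blow up.

\medskip
Thus the \'etale realization is an equivalence of categories
$$\varinjlim_{\X}\,\{\text{$F$-crystals on }\X\}\longrightarrow\{\text{pointwise crystalline $\mathbb Z_p$-local systems on }X\}.$$
\end{thm}

The models we obtain are in general singular. Theorem \ref{T1} applies, for instance, to $R^if_*\mathbb Z_p$ modulo torsion for each proper smooth morphism $f$ to $X$ whose classical fibers have good reduction. The family itself need not have a smooth model.

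The proof is local around a point of $X$ and it has three parts. Firstly, we replace resolution of singularities by the fact that valuation rings are unions of complete intersections (Proposition \ref{P1}). Secondly, we spread out Kedlaya's theorem on vector bundles over the punctured spectrum of $\Ainf$ (Lemma \ref{L3}). Together with de Jong's alterations and Guo's theorem, this gives an $F$-crystal on a finite ramified cover. Thirdly, we descend this $F$-crystal. Guo and Yang descend isocrystals along certain covers between smooth models by showing that inertia acts trivially on them. We follow this idea, but our covers are singular and we have to descend the crystal itself. For this we prove the criterion below.

We call an algebra {\it good} if it is syntomic and becomes smooth after inverting $p$. Let $\E$ be an $F$-crystal on a finitely generated $O$-algebra $T$, by which we mean on $\Spf(\widehat T)$. An {\it \'etale section} $s$ of $\E$ is a global section of its \'etale realization. It is {\it integral} if it comes from a Frobenius invariant section of $\E$. Let $\bar O$ be the ring of integers of $\bar K$. A {\it point} of $T$ is an $O$-algebra homomorphism $z:T\to\bar O$. We write $\bar z:T\to\bar k$ for its reduction and $\E(\bar z)$ for the value of $\E$ on the corresponding prism $(W(\bar k),(p))$. By the theorem of Bhatt--Scholze, $z^*s$ is integral over the ring of integers of a finite extension of $K$. Let $s[z]\in\E(\bar z)$ be its value.

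\begin{thm}\label{T2}
Let $\E$ be an $F$-crystal on a good $O$-algebra $T$. An \'etale section $s$ of $\E$ is integral if and only if $s[z]$ depends only on $\bar z$.
\end{thm}

Section \ref{S2} collects the properties of $F$-crystals that we need. Section \ref{S3} deals with valuation rings and Section \ref{S4} with fixed points of inertia. Theorems \ref{T2} and \ref{T1} are proved in Sections \ref{S5} and \ref{S6}. The next two corollaries are proved in Section \ref{S7}. The first one is an analogue of \cite{GV}, Thm. 1 (a) for all weights. It has no condition on ramification, and by the examples of \cite{VZ} the blow up in it cannot be omitted.

\begin{cor}\label{C1}
Let $\X$ be a regular model of $X$. Let $\mathbb L$ be a $\mathbb Z_p$-local system on $X$ which is crystalline over the completed local rings of $\X$ at the generic points of its special fiber. Then $\mathbb L$ is the \'etale realization of an $F$-crystal on an admissible blow up of $\X$.
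\end{cor}

\begin{cor}\label{C2}
Let $\mathcal G$ be a parahoric group scheme over $\mathbb Z_p$. Let $\mathbb P$ be a pro-\'etale $\mathcal G(\mathbb Z_p)$-torsor on $X$ whose associated local systems are pointwise crystalline. Then on some model of $X$ there exists a prismatic $\mathcal G$-torsor $\mathcal P$, with an isomorphism $\varphi^*\mathcal P[1/I]\to\mathcal P[1/I]$, whose \'etale realization is $\mathbb P$.
\end{cor}

A hat denotes $p$-adic completion, or $(p,I)$-adic completion in the case of prisms. A morphism $\E\to\E'$ is the same as an invariant section of $\E^\vee\otimes\E'$, so all that we say about sections applies to morphisms.

\section{Basic properties of $F$-crystals}\label{S2}

\subsection{Known results}

The \'etale sections of $\E$ are the invariant sections of $\E[1/I]^\wedge_p$, see \cite{BS2}, Cor. 3.8. We will use the following theorems.

\begin{fact}\label{F1}
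Let $L$ be a finite extension of $K$, with ring of integers $O_L$.

\medskip
{\bf (a)} The \'etale realization is an equivalence between $F$-crystals on $O_L$ and $\mathbb Z_p$-lattices in crystalline representations of the Galois group of $L$.

\smallskip
{\bf (b)} On a smooth formal $O_L$-scheme, each \'etale section of an $F$-crystal is integral.

\smallskip
{\bf (c)} On a strictly semistable formal $O_L$-scheme, each pointwise crystalline local system is the \'etale realization of an analytic $F$-crystal.

\smallskip
{\bf (d)} Let $C^+$ be an open bounded valuation subring of a complete algebraically closed extension of $K$. Each vector bundle over the punctured spectrum of $\Ainf(C^+)$ is free.
\end{fact}

Part (a) is \cite{BS2}, Thm. 5.6. Part (b) is the full faithfulness in the main theorems of \cite{GR} and \cite{DLMS1}. Part (c) is a case of \cite{G}, Thm. A (v), which builds on \cite{GY} and \cite{DLMS2}. For the local freeness of Guo's crystal outside $V(p,I)$ see \cite{G}, Subsect. 1.3. For (d) see \cite{Ke}, Thms. 2.7 and 3.8 and \cite{SW}, Prop. 14.2.6.

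\subsection{Syntomic algebras}\label{SS22}

A prism $(B,(d))$ is {\it transversal} if $B/d$ has no $p$-torsion. Then $d,p$ and $p,d$ are regular sequences. So $B$ injects into $B[1/d]^\wedge_p$, and it is the ring of functions on its punctured spectrum.

Let $T$ be a syntomic $O$-algebra. The quasiregular semiperfectoid rings $S$ that are quasisyntomic over $\widehat T$ form a basis of the quasisyntomic topology, and their initial prisms $\Delta_S$ are transversal. An $F$-crystal on $T$, or a section of it, is the same as a compatible system over the $\Delta_S$. See \cite{BS1}, Props. 7.10 and 7.11 and \cite{BS2}, Prop. 2.14. This gives:

\begin{fact}\label{F2}
Let $T\to T'$ be a faithfully flat syntomic homomorphism of syntomic $O$-algebras. The \'etale realization is faithful on $F$-crystals on $T$, and $F$-crystals descend from $T'$ to $T$. An \'etale section over $T$ is integral if it is so over $T'$.
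\end{fact}

Zariski locally we have $\widehat T=O\langle x_1,\ldots,x_n\rangle/(f_1,\ldots,f_m)$, where $\pi,f_1,\ldots,f_m$ is a regular sequence. Let $E\in W(k)[u]$ be the Eisenstein polynomial of $\pi$. Let $\widetilde P=W(k)[[u]]\langle x_1,\ldots,x_n\rangle$, with $\varphi(u)=u^p$ and $\varphi(x_i)=x_i^p$. We lift the $f_j$ to $\widetilde P$ and form the prismatic envelope
$$B_T:=\widetilde P\{f_1/E,\ldots,f_m/E\}^\wedge.$$
By the Hodge--Tate comparison (\cite{BS1}, Ex. 7.9), $B_T/E$ is the completion of a filtered union whose graded pieces are the divided powers of the conormal module $\widehat T^m$. Thus $B_T/E$ is the completion of a free $\widehat T$-module and $B_T$ is transversal. If $S$ contains compatible $p$-power roots of $\pi$ and of the $x_i$, their Teichm\"uller lifts define a morphism $B_T\to\Delta_S$. Such rings $S$ still form a basis.

\begin{lemma}\label{L1}
Let $T$ be as above and let $s$ be an \'etale section of an $F$-crystal $\E$ on $T$.

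\medskip
{\bf (a)} If the value of $s$ on $B_T$ lies in $\E(B_T)$, then $s$ is integral.

\smallskip
{\bf (b)} Let $(T_\alpha)$ be a family of algebras, each of which is either a localization $T[1/h]$ or a quotient of $\widehat T$ by a sequence that is regular modulo $\pi$. If $T/p\to\prod T_\alpha/p$ is injective and $s$ is integral over each $T_\alpha$, then $s$ is integral.
\end{lemma}

\pf In (a), the value of $s$ on each $\Delta_S$ of the last basis lies in $\E(\Delta_S)$. These elements are compatible and invariant, as $\Delta_S$ is transversal.

For (b) let $B=B_T$. Let $B_\alpha$ be the completed localization of $B$, or the envelope obtained by adding the new equations. The map $B/(p,E)\otimes_TT_\alpha\to B_\alpha/(p,E)$ is injective, as it is so on graded pieces. As $B/(p,E)$ is free over $T/p$, it injects into $\prod B_\alpha/(p,E)$. By d\'evissage the same holds modulo $(p^i,E^j)$. Hence an element of $\E(B)[1/E]/p^i$ that has no pole over any $B_\alpha$ has no pole. So (a) applies.\qed

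\begin{lemma}\label{L2}
If $T$ is strictly semistable over some $O_L$, then each \'etale section of an $F$-crystal on $T$ is integral.
\end{lemma}

\pf The smooth locus is dense in $\Spec(T/p)$, which has no embedded points. We apply Lemma \ref{L1} (b) over $O_L$ and Fact \ref{F1} (b).\qed

\subsection{Extending vector bundles}

The next lemma shows that the conclusion of Fact \ref{F1} (d) is forced by finitely many equations modulo $p$.

\begin{lemma}\label{L3}
Let $P$ be a $p$-torsion free perfectoid ring. Let $\mathcal V$ be a vector bundle of rank $r$ over the punctured spectrum of $\Ainf(P)$. Let $P\to C^+$ be a homomorphism, with $C^+$ as in Fact \ref{F1} (d). Then there exist a finitely presented $P/p$-algebra $Q$ and a $P/p$-algebra homomorphism $Q\to C^+/p$ with the following property. If $(B,I)$ is a transversal prism over $P$ and $P/p\to B/(p,I)$ extends to $Q$, then $\mathcal V$ becomes free over the punctured spectrum of $B$.
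\end{lemma}

\pf Let $\mathbb A=\Ainf(P)$ and let $d$ generate the kernel of $\mathbb A\to P$. We extend $\mathcal V$ to a finitely presented $\mathbb A$-module $M$, the cokernel of a matrix $\rho$. As $M[1/p]$ and $M[1/d]$ are projective, there exists $e$ such that the endomorphisms $p^e$ and $d^e$ of $M$ factor through free modules. So they kill $\Ext^i_{\mathbb A}(M,-)$ for $i>0$.

By Fact \ref{F1} (d) there is a map $M\otimes\Ainf(C^+)\to\Ainf(C^+)^r$ which is an isomorphism over the punctured spectrum. Thus there exist $c$ and matrices $\alpha,\beta,\beta'$ over $\Ainf(C^+)$, with $\alpha$ having $r$ rows, such that
\begin{equation}\label{E1}
\alpha\rho=0,\qquad\alpha\beta=p^c,\qquad\alpha\beta'=d^c.
\end{equation}
Let $J=(p,d)$ and $J_i=(p^i,d^i)$. We fix $n$ with $J^{n+1}\subset J_{c+1+2e}$. Let $\mathbb A\to W_{n+1}(P/p)$ be $\varphi^{-n}$ followed by the projection. Let $Q$ represent the solutions of (\ref{E1}) in Witt vectors of length $n+1$ over $P/p$-algebras. It is finitely presented, and our solution gives $Q\to C^+/p$.

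Let $B$ be as in the statement. The last ghost component induces a ring homomorphism $W_{n+1}(B/J)\to B/J^{n+1}$. Its composite with $\mathbb A\to W_{n+1}(B/J)$ is the structure map, as one checks on Teichm\"uller elements. So (\ref{E1}) has a solution in $B/J_{c+1+2e}$.

There are exact sequences $0\to B\to B^2\to J_iB\to0$. The inclusion $J_{i+e}B\subset J_iB$ is covered by $\textup{diag}(p^e,d^e)$ on $B^2$ and by $(pd)^e$ on $B$. These maps induce zero on $\Ext^1(M,B^2)$ and on $\Ext^2(M,B)$. Hence $\Ext^1(M,J_{i+2e}B)\to\Ext^1(M,J_iB)$ is zero. Therefore the reduction of $\alpha$ modulo $J_{c+1}$ lifts to a map $M\otimes B\to B^r$.

Let $H$ be the cokernel of this map. The last two equations of (\ref{E1}) give $J_cH\subset J_{c+1}H\subset J\cdot J_cH$. So $J_cH=0$ by Nakayama's lemma. Over the punctured spectrum our map is thus a surjection between vector bundles of rank $r$, hence an isomorphism.\qed

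\subsection{A boundedness lemma}

Let $(B,(d))$ be a transversal prism. Let $B^+$ be the $d$-adic completion of $B[1/p]$. We have $B\cap d^jB^+=d^jB$. Let $y=d^p/p$ and let $B^\circ\subset B^+$ be the ring of all sums $\sum_{i\ge0}b_iy^i$ with $b_i\in B$. If such a sum is zero, then $d^p$ divides $b_0$. Repeating this, we get $B^\circ=B[[y]]/(py-d^p)$. The ring $B^\circ$ is $y$-adically complete and $B^\circ/y=B/d^p$, so it is $p$-adically complete. We have $\varphi(d)=p(\delta(d)+y)$, where $\delta(d)+y$ is a unit. We extend $\varphi$ to $B^\circ$ by $\varphi(y)=p^{p-1}(\delta(d)+y)^p$.

Let $M$ be a finite projective $B$-module, let $N=\varphi^*M$, and let $F:N[1/d]\to M[1/d]$ be an isomorphism. The rule $\Phi(n)=1\otimes F(n)$ defines a $\varphi$-linear endomorphism $\Phi$ of $N\otimes B^\circ[1/p]$. The next lemma is a form of the boundedness of descent data in \cite{BS2} and \cite{GR}. Its proof is an iteration of the kind used by Du and Liu \cite{DL}.

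\begin{lemma}\label{L4}
Let $\nu\in N\otimes B^\circ[1/p]$ be such that $\Phi(\nu)=\nu$ and $F(\nu)\in M\otimes B^+$. Then $F(\nu)\in M[1/p]$ and $\nu=1\otimes F(\nu)$.
\end{lemma}

\pf Let $N^\circ=N\otimes B^\circ$. We can assume that $\nu\in N^\circ$. Let $h\ge0$ be such that $F(N)\subset d^{-h}M$, and let $l=h+1$. Then $F(y^lN^\circ)\subset M\otimes B^+$ and $\Phi(y^lN^\circ)\subset pN^\circ$. Also $N^\circ\subset p^{-l}N+y^lN^\circ$.

We show by induction on $j\ge0$ that $\nu\in p^{-l}N+p^jN^\circ$. If this holds for $j$, we can write $\nu=b+p^jy^ln$ with $b\in p^{-l}N$ and $n\in N^\circ$. Then $F(b)$ lies in both $M\otimes B^+$ and $p^{-l}M[1/d]$, hence in $p^{-l}M$. So $\nu=\Phi(\nu)$ lies in $p^{-l}N+p^{j+1}N^\circ$.

We have $B\cap p^jB^\circ\subset(p,d)^j$. Indeed, if $b=p^j\sum b_iy^i$, then $b-\sum_{i<j}b_ip^{j-i}d^{pi}$ lies in $B\cap d^{pj}B^+$. Thus the elements of $p^{-l}N$ that approximate $\nu$ converge $(p,d)$-adically. As $d^p\in pB^\circ$, their limit is $\nu$. So $\nu\in N[1/p]$, and both assertions follow.\qed

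\section{On valuation rings}\label{S3}

All valuation rings in this section and in Section \ref{S6} dominate $O$ and become fields after inverting $p$.

\begin{prop}\label{P1}
Let $V_0\subset V$ be an extension of valuation rings, with fraction fields $F_0\subset F$ and value groups $\Gamma_0\subset\Gamma$. We assume that $V_0=O$ or that $\Gamma/\Gamma_0$ is torsion. Then each finite subset of $V$ is contained in a good $V_0$-subalgebra of $V$.
\end{prop}

Popescu obtained statements of this type under further hypotheses, see \cite{P1} and \cite{P2}. We prove the form we need by means of MacLane's key polynomials, described through minimal pairs as in \cite{APZ}. See also \cite{NS}.

\subsection{Monomial algebras}

Let $w_1,\ldots,w_r\in\Gamma$ be torsion modulo $\Gamma_0$. Let $\mu$ be the monomial valuation on $F_0[U_1^{\pm1},\ldots,U_r^{\pm1}]$ with $\mu(U_i)=w_i$. Let $\Lambda$ be the subring defined by $\mu\ge0$. A {\it monomial} is an element $cU^m$ with $c\in F_0^\times$. We choose $e\ge1$ and monomials $Z_i=c_iU_i^e$ of value $0$.

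\begin{lemma}\label{L5}
Each finite subset of $\Lambda$ is contained in a subalgebra $\Lambda'$ which is generated by monomials, is finite free and syntomic over $V_0[Z_1^{\pm1},\ldots,Z_r^{\pm1}]$, and satisfies $\Lambda'[1/p]=\Lambda[1/p]$.
\end{lemma}

\pf For a lattice $L\subset\mathbb Z^r$, let $\Lambda(L)$ be the part of $\Lambda$ with exponents in $L$. We have $\Lambda(e\mathbb Z^r)=V_0[Z_1^{\pm1},\ldots,Z_r^{\pm1}]$. Let $L\subset L'$ have prime index $\ell$. Call a monomial of $\Lambda(L')$ {\it new} if its exponent is not in $L$. We claim that for each finite set of new monomials there exists a new monomial $Y$ such that all of them lie in $\bigoplus_{j<\ell}\Lambda(L)Y^j$. The lemma follows by applying the claim, from the top down, along a chain of prime steps from $e\mathbb Z^r$ to $\mathbb Z^r$. At each step we add $Y^\ell$ to the monomials that have to be treated.

Let $\gamma$ be the least value of the given monomials. If some new $Y$ has $\ell\mu(Y)\le\gamma$, it works. Otherwise the values of new monomials are bounded below by $\gamma/\ell>0$. So there exists a new $Y$ such that no new monomial has value at most $\mu(Y)/2$. This property persists if $Y$ is replaced by a new monomial of smaller value.

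Let $Y'$ be a given monomial, and let $0<j<\ell$ be such that $Y'/Y^j$ has exponent in $L$. Suppose that $\mu(Y')<j\mu(Y)$. Let $q<j$ be maximal with $q\mu(Y)\le\mu(Y')$, and let $Y_1=Y'/Y^q$. The monomial $Y_1$ is new. If $q<j-1$, then $Y/Y_1$ is new as well, and one of the two has value at most $\mu(Y)/2$. Hence $q=j-1$. So $Y_1$ has the same class modulo $L$ as $Y$, it has smaller value, and $\mu(Y')\ge j\mu(Y_1)$. Replacing $Y$ by $Y_1$ takes care of $Y'$ and does not affect the monomials already treated.\qed

\subsection{Proof of Proposition \ref{P1}}

{\bf Reductions.} The conclusion is transitive in towers $V_0\subset V_1\subset V$. Indeed, a good $V_1$-subalgebra of $V$ descends to a good algebra over a large good $V_0$-subalgebra of $V_1$, and the descended algebra injects into $V$ by flatness. We can also assume that $F/F_0$ is finitely generated.

Let $V_0=O$ and let the values of $x_1,\ldots,x_s\in F$ form a basis of $(\Gamma/\Gamma_0)\otimes\mathbb Q$. The valuation is monomial on $K(x_1,\ldots,x_s)$. By Perron's algorithm (\cite{GaR}, Thm. 6.1.31), finitely many positive elements of the ordered group generated by $\pi,x_1,\ldots,x_s$ lie in the monoid generated by a positive basis $Y_0,\ldots,Y_s$ of it. So each finite subset of $V\cap K(x_1,\ldots,x_s)$ lies in a localization of a subalgebra $O[Y_0,\ldots,Y_s]/(Y^a-\pi)$, and this is good.

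Thus we can assume that $\Gamma/\Gamma_0$ is torsion and that $F=F_0(\theta)$, where $\theta$ has degree $n\in\{2,3,\ldots,\infty\}$.

\medskip\noindent
{\bf Key polynomials.} We extend the valuation $v$ to $\bar F$. For a polynomial $g(t)$ we write $v(g)=v(g(\theta))$. For $b\in\bar F_0$ of degree less than $n$, let $\epsilon(b)=v(\theta-b)$. Let $v_b$ be the Gauss valuation on $\bar F_0[t]$ with center $b$ and $v_b(t-b)=\epsilon(b)$. As $v_b(t-a)=\min(\epsilon(a),\epsilon(b))$, we have $v_b(g)\le v(g)$. Equality holds if and only if $\epsilon(a)\le\epsilon(b)$ for all roots $a$ of $g$.

We call $b$ {\it minimal} if $\epsilon(a)<\epsilon(b)$ for all $a$ of smaller degree over $F_0$, and $\epsilon(a)\le\epsilon(b)$ for all conjugates $a$ of $b$. Let $Q$ be the minimal polynomial of such a $b$. If $g=\sum g_jQ^j\in F_0[t]$ with $\deg g_j<\deg Q$, then
\begin{equation}\label{E2}
v_b(g)=\min_jv(g_jQ^j).
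\end{equation}
To see this, we rescale the disc that defines $v_b$ to the unit disc. Up to constant factors, each non-zero $g_j$ then reduces to a non-zero constant and $Q$ reduces to a non-constant polynomial. So the terms of least value cannot cancel.

Let $\mathcal F$ be a finite set of non-zero polynomials of degree less than $n$, with $t\in\mathcal F$. Let $a$ maximize $\epsilon$ among their roots. Let $b$ have the least degree subject to $\epsilon(b)\ge\epsilon(a)$, and let it maximize $\epsilon$ among its conjugates. Then $b$ is minimal, $\deg b\le\deg a$, and $v_b=v$ on $\mathcal F$.

We write the given elements of $V$ as quotients of members of such a set $\mathcal F$, and we repeat the last construction with decreasing degrees. We get minimal elements $b_r,\ldots,b_1$, with minimal polynomials of degrees $\deg Q_r>\cdots>\deg Q_1=1$, and finite sets $\mathcal F=\mathcal F_r,\ldots,\mathcal F_0$ such that:

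\medskip\noindent
{\bf (i)} $v_{b_i}=v$ on $\mathcal F_i$;

\smallskip\noindent
{\bf (ii)} $\mathcal F_{i-1}$ consists of polynomials of degree less than $\deg Q_i$, and it contains the non-zero coefficients of the $Q_i$-expansions of the members of $\mathcal F_i$ and of $Q_{i+1}=\sum_ja_{ij}Q_i^j$.

\medskip\noindent
Here $Q_{r+1}$ is the minimal polynomial of $\theta$ if $n<\infty$, and it is omitted otherwise. We put $r'=r$ in the first case and $r'=r-1$ in the second one. For $i<r$ we have $\epsilon(b_{i+1})>\epsilon(b_i)$. Hence $v(Q_{i+1})>v_{b_i}(Q_{i+1})$ for all $i\le r'$.

\medskip\noindent
{\bf The equations.} We take $w_i=v(Q_i)$ and map $\Lambda$ to $V$ by $U_i\mapsto Q_i(\theta)$. Iterated expansion turns $g\in\mathcal F_i$ into a polynomial $\tilde g\in F_0[U_1,\ldots,U_i]$. By (\ref{E2}) and (i) we have $\mu(\tilde g)=v(g)$. For $i\le r'$ let
$$H_i=U_{i+1}-\sum_j\tilde a_{ij}U_i^j,\qquad\text{with }U_{r+1}=0.$$
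The term $U_{i+1}$ is not among the terms of least value of $H_i$. The quotient $F_0[U_1,\ldots,U_r]/(H_1,\ldots,H_{r'})$ is $F$ if $n<\infty$ and $F_0[t]$ otherwise.

For $G\ne0$, let $G^*\in\Lambda$ be $G$ divided by one of its terms of least value. Each $\tilde g^*$ maps to a unit of $V$. Each given element of $V$ is the image of a monomial of $\Lambda$ times a quotient of two such units.

Let $k_0$ be the residue field of $V_0$. We have $\Lambda/\{\mu>0\}=k_0[Y_1^{\pm1},\ldots,Y_r^{\pm1}]$, where $Y_i$ is a monomial of value $0$ in $U_1,\ldots,U_i$ with the least positive exponent of $U_i$. We choose $\Lambda'$ as in Lemma \ref{L5}, containing the $Y_i^{\pm1}$, the $H_i^*$, the $\tilde g^*$, and the monomials of the previous paragraph. A monomial of positive value is nilpotent in $\Lambda'\otimes k_0$, since its $e$-th power is a non-unit of $V_0$ times a unit. So the reduced special fiber of $\Lambda'$ is the torus with coordinates $Y_1,\ldots,Y_r$.

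On this torus $H_i^*$ is a non-zero Laurent polynomial in $Y_i$. Up to monomials in $Y_1,\ldots,Y_{i-1}$, its non-zero coefficients are among the $\tilde a_{ij}^*$. After inverting these coefficients, $H_i^*=0$ makes $Y_i$ integral over the preceding variables. Therefore
$$A:=\Lambda'\big[\text{all }1/\tilde g^*\big]/(H_1^*,\ldots,H_{r'}^*)$$
has special fiber of dimension at most $r-r'$. So $A$ becomes syntomic over $V_0$ after inverting an element that maps to a unit of $V$ (\cite{St}, Tag 00ST). Its generic fiber is a localization of $F_0[t]$ or is $F$. Hence it is good, and by flatness it injects into $V$. It contains the given elements.\qed

By Proposition \ref{P1}, $V$ is the filtered union of its good $O$-subalgebras. Applying the proposition also to an algebraic extension and descending, we get:

\begin{lemma}\label{L6}
Let $V\subset V'$ be an algebraic extension of valuation rings, and let finite subsets of $V$ and $V'$ be given. They are contained in subalgebras $A\subset V$ and $A'\subset V'$ such that $A$ is good over $O$ and $A'$ is good and faithfully flat over $A$.
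\end{lemma}

\subsection{Neighborhoods of a point of $X$}\label{SS33}

Let $\X$ be a model and let $x\in X$. Let $V$ be a strict henselization of the valuation ring $k(x)^+$. Let $\Spf(R_i)$ run through the affine \'etale neighborhoods of the geometric specialization of $x$ in the admissible blow ups of $\X$. The limit of these blow ups is the locally ringed space $(X,\mathcal O_X^+)$, and $\mathcal O^+_{X,x}/p^N=k(x)^+/p^N$. So $\varinjlim R_i/p^N=V/p^N$ for all $N$.

We fix a Zariski neighborhood $\Spf(R)$ in this system, with elements $u_1,\ldots,u_n\in R$ that define an \'etale map from its generic fiber to the polydisc. For a $p$-torsion free ring $A$, let $A_N$ be the polynomial ring
$$A_N:=A[t_1/p^N,\ldots,t_n/p^N].$$
Thus $A_N\subset A_{N+1}$.

\begin{lemma}\label{L7}
There exist a good $O$-subalgebra $A^0\subset V$, an integer $N_0$, and a homomorphism $\iota:R\to\widehat{A^0_{N_0}}$ with the following property. For each good $A$ with $A^0\subset A\subset V$ and each $N\ge N_0$, some structure map $R\to R_i$ is the composite of $\iota:R\to\widehat{A_N}$ with a homomorphism $\widehat{A_N}\to R_i$.
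\end{lemma}

\pf We use Newton's lemma in the form of \cite{E}, Lem. 1. For a flat algebra with smooth generic fiber there is a constant $c$ as follows. For $N>2c$, each homomorphism from it to $R'/p^N$, with $R'$ complete and $p$-torsion free, is congruent modulo $p^{N-c}$ to a homomorphism to $R'$. In the case of $R$ one can prescribe the lifts of the images of the $u_j$. Moreover, two homomorphisms $R\to R'$ that agree on the $u_j$ and modulo $p^{c+1}$ are equal.

Let $c$ be the constant of $R$ and let $N_0>2c$. Let $a_j\in V$ be the image of $u_j$. The map $R\to V/p^{N_0}$ factors through $A^0/p^{N_0}$, with $u_j\mapsto a_j$, for a large good $A^0$. We lift it to $\iota$ with $\iota(u_j)=a_j+t_j$.

Given $A$ and $N$, Newton's lemma for $A$ gives $\beta:A\to R_i$ which induces the natural map $A\to V/p^N$. After increasing $i$ we have $u_j-\beta(a_j)\in p^NR_i$, and we put $\beta(t_j)=u_j-\beta(a_j)$. Then $\beta\circ\iota$ agrees with the structure map on the $u_j$. After increasing $i$ once more it agrees with it modulo $p^{c+1}$. So the two maps are equal.\qed

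\section{On fixed points of inertia}\label{S4}

We need to know that inertia at a valuation is already seen at classical points. This is close to the theorem of H\"ubner and Temkin \cite{HT} on the wild locus. We deduce the statement we need from a lemma of Kerz and Schmidt and from equivariant alterations.

\begin{lemma}\label{L8}
Let $\mathcal C$ be a semistable curve with smooth generic fiber over an excellent henselian discrete valuation ring of mixed characteristic $(0,p)$ and algebraically closed residue field. Let $\sigma$ be an automorphism of $\mathcal C$ of order a power of a prime $\ell$. We assume that it covers an automorphism of the base which is trivial on the residue field, and that it fixes a closed point $\xi$ of the special fiber. Then $\sigma$ fixes infinitely many closed points of the generic fiber that specialize to $\xi$.
\end{lemma}

\pf We can assume that $\sigma\neq1$. Let $\mathcal O$ be the local ring at $\xi$. If it is singular, the exceptional locus of its minimal resolution is a chain of projective lines, on which $\sigma$ has a fixed point. If we blow up a regular fixed point, then $\sigma$ has a fixed point on the exceptional line. We get an infinite sequence of infinitely near fixed points. The union of their local rings is a valuation ring whose inertia group contains $\sigma$.

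Let $H=\langle\sigma\rangle$. The subgroup $\langle\sigma^\ell\rangle$ defines an extension of degree $\ell$ of $\Frac(\mathcal O^H)$, and it is ramified at this valuation. Let $\mathcal Z$ be a resolution of $\Spec(\mathcal O^H)$ and let $\zeta\in\mathcal Z$ be the center of the valuation. By Zariski--Nagata purity, the extension is ramified along a divisor through $\zeta$. By \cite{KS}, Lem. 2.4, each dense open subset of $\Spec(\mathcal O_{\mathcal Z,\zeta})$ on which the extension is \'etale meets an integral curve along whose normalization it is ramified.

So there are infinitely many height one primes of $\mathcal O^H$, not containing $p$, at which the extension does not split. Their decomposition groups are not contained in $\langle\sigma^\ell\rangle$, hence are equal to $H$. Thus $\sigma$ fixes the primes of $\mathcal O$ above them.\qed

\begin{prop}\label{P2}
Let $V$ be a strictly henselian valuation ring that dominates $O$. Let $\sigma$ be an $O$-automorphism of $V$ of prime power order which is trivial on the residue field. Let $Z\subset V$ be a finitely generated $O$-subalgebra stable under $\sigma$, and let $\mathfrak p=Z\cap\mathfrak m_V$. Then there exist a point $w:Z\to\bar O$ and an element $\tau$ of the inertia group of $K$ such that $w\circ\sigma=\tau\circ w$ and $\bar w(\mathfrak p)=0$.
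\end{prop}

\pf We can replace $O$ by its strict henselization in $V$, on which $\sigma$ is trivial, and $Z$ by the algebra it generates. It then suffices to find a closed point of $\Spec(Z[1/p])$ that is fixed by $\sigma$ and specializes into $V(\mathfrak p)$.

We choose an equivariant projective compactification of $\Spec(Z)$ and apply \cite{dJ2}, Thm. 5.9 to its normalization, over the integral closure of $O$ in $\Frac(Z)$. We get a finite group $G$ that maps onto the group generated by $\sigma$, a $G$-equivariant tower $X_e\to\cdots\to X_0$ of projective semistable curves with $X_0$ finite over $O$, and an equivariant alteration from $X_e$ to the compactification. The $G$-invariants of the function field of $X_e$ are the $\sigma$-invariants of $\Frac(Z)$. Moreover there are closed subsets $D_i\subsetneq X_i$ such that $X_{i+1}$ is smooth over $X_i\setminus D_i$. For $i>0$, $D_i$ is the union of the preimage of $D_{i-1}$ and of finitely many sections.

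We extend the valuation to the function field of $X_e$. Inertia groups map onto inertia groups, so $\sigma$ lifts to an inertia element $\sigma'$ of prime power order. It fixes each point in the closure of the center of the valuation on $X_e$. We choose a closed point $\xi_e$ in this closure which maps to $\Spec(Z)$. Its image lies in $V(\mathfrak p)$. Let $\xi_i\in X_i$ be the image of $\xi_e$.

We construct closed points $\eta_i\notin D_i$ of the generic fibers of the $X_i$ that are fixed by $\sigma'$ and specialize to $\xi_i$. Let $\eta_0$ be the generic point of $X_0$. Given $\eta_{i-1}$, we apply Lemma \ref{L8} to the pullback of $X_i$ to the ring of integers of its residue field, and we avoid the sections. The image of $\eta_e$ is the point we want.\qed

\section{Proof of Theorem \ref{T2}}\label{S5}

The condition is clearly necessary. We assume that $s[z]$ depends only on $\bar z$.

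\subsection{Reduction to finite algebras}

The question is local, so we can assume that $T$ has a presentation as in Subsection \ref{SS22}. Then $T/\pi$ is Cohen--Macaulay and equidimensional. By Noether normalization, $\widehat T$ is finite and locally free over some $O\langle t_1,\ldots,t_e\rangle$. For $j\ge1$ let
$$T_j=\widehat T/(t_1^j-pc_1,\ldots,t_e^j-pc_e).$$
As $\widehat T[1/p]$ is reduced of characteristic $0$, we can choose $c_1,\ldots,c_e\in O$ such that $T_j[1/p]$ is \'etale over $K$. The map $T/p\to\prod_jT_j/p$ is injective. By Lemma \ref{L1} (b) we can thus assume that $T$ is finite over $O$.

By Fact \ref{F2} we can make a finite unramified extension of $K$ and pass to a factor of $T$. So we can assume that $T$ is local and that all factors of $T[1/p]$ have residue field $k$. Then all $s[z]$ are equal to one invariant element $\nu\in\E(W(k))$.

We choose a presentation $T=O\langle x_1,\ldots,x_n\rangle/(f_1,\ldots,f_n)$ such that $z(x_i)\ne0$ for all $i$ and all points $z$. The matrix $(\partial f_j/\partial x_i)$ is invertible at each $z$. Let $B=B_T$ and let $C$ be the completion of $\bar K$.

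\subsection{The prism $B$ has enough points}

\begin{lemma}\label{L9}
Let $\alpha$ run through the morphisms of prisms $B\to\Ainf(O_C)$ that lie over points of $T$. The induced map $B/E\to\prod_\alpha O_C$ is injective.
\end{lemma}

\pf Let $\bar B_z=B/E\,\widehat\otimes_{T,z}\,O_C$. As $B/E$ is the completion of a free $T$-module, it injects into $\prod_z\bar B_z$, and each $\bar B_z$ has no $p$-torsion. We fix $z$ and compatible $p$-power roots of $\pi$, of the $z(x_i)$, and of $1$, the last system $\varepsilon$ being primitive. For $a\in\mathbb Z_p^n$, the rules $u\mapsto[\pi^\flat]$ and $x_i\mapsto[z(x_i)^\flat\varepsilon^{a_i}]$ define a morphism $\alpha_a$. Let $\bar\alpha_a:\bar B_z\to O_C$ be the induced map.

Let $e_j=f_j/E\in B$. For $i\ge1$ we have $\varphi^i(E)\varphi^i(e_j)=\varphi^i(f_j)$, and $\varphi^i(E)$ is a non-zero element of $O$ modulo $E$. So the image of $\varphi^i(e_j)$ in $\bar B_z$ is a constant. The $\delta$-structure attaches to $e_j$ a Witt vector over $\bar B_z$ with ghost components $\varphi^i(e_j)$. We subtract from it its image under $\bar\alpha_0$. The difference has ghost components $(e_j',0,0,\ldots)$, where $e_j'=e_j-\bar\alpha_0(e_j)$.

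The kernel of Frobenius on Witt vectors is the divided power hull of $\mathbb G_a$ (\cite{BL}, Lem. 3.4.11). So $e_j'$ has divided powers in $\bar B_z$, and the $O_C$-algebra they generate contains the components of our Witt vector. Hence it contains all $\delta^i(e_j)$. These generate $\bar B_z$ topologically. Thus each element of $\bar B_z$ is a series $\sum c_m(e')^m/m!$ with $c_m\in O_C$ tending to $0$.

Let $\varrho\in O_C$ be the image of $([\varepsilon]-1)/E([\pi^\flat])$. It is non-zero. By Taylor's formula,
$$\bar\alpha_a(e_j')=\varrho\sum_ia_i\,z(x_i)\,z(\partial f_j/\partial x_i).$$
This is an invertible linear change of variables. If a series as above is killed by all $\bar\alpha_a$, it gives a power series in $a$ that converges and vanishes on a neighborhood of $0$ in $\mathbb Z_p^n$. So all $c_m$ are zero.\qed

\subsection{End of the proof}

We first spread out $\nu$ by Dwork's trick. Let $(B',(d))$ be any transversal prism over $T$. Let $D$ be the completed divided power envelope of $(d)$ in $B'$. By \cite{BS1}, Cor. 2.39, $(D,(p))$ is a prism and $\varphi:B'\to D$ is a morphism of prisms. Hence $\E(D)=\varphi^*\E(B')\otimes D$.

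For large $j$, the $j$-th power of the Frobenius of $T/p$ factors through $k$. This gives an isomorphism between $\varphi^{j*}\E(D)$ and $\E(W(k))\otimes D$, for a suitable $\delta$-map $W(k)\to D$. Applying the Frobenius of $\E$ to $\nu\otimes1$ $j$ times, we get an element of $\E(D)[1/p]$. As $\nu$ is invariant, this element is invariant and does not depend on $j$.

As $\varphi(d)\in pB'^\circ$, the Frobenius of $B'$ extends to a homomorphism $D\to B'^\circ$. Applying $\Phi$ semilinearly along it, we get a $\Phi$-invariant element
$$\nu_{B'}\in\varphi^*\E(B')\otimes B'^\circ[1/p].$$
It is functorial in $B'$. Suppose that $B'$ lies over a point $z$, that is, over the ring of integers of a factor of $T[1/p]$. The same construction applies to this ring, over which $\nu$ is the value of the integral section $z^*s$. Thus $F(\nu_{B'})$ is the value of $z^*s$ on $B'$.

We now take $B'=B$ and $M=\E(B)$. The element $F(\nu_B)\in M\otimes B^+[1/E]$ has no pole after applying any $\alpha$ of Lemma \ref{L9}. If it had a pole, its leading coefficient would be a non-zero element of $M/E[1/p]$ killed by all $\alpha$. This is impossible by Lemma \ref{L9}. So Lemma \ref{L4} gives $F(\nu_B)\in p^{-l}M$ for some $l$.

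By functoriality, $p^lF(\nu_{\Delta_S})\in\E(\Delta_S)$ for each $S$ that admits a morphism $B\to\Delta_S$. These elements form an invariant section of $\E$. Its \'etale realization agrees with $p^ls$ at each point of $T$, so it is $p^ls$. Hence the value of $s$ on $B$ lies in $M[1/p]\cap M[1/E]^\wedge_p$. This intersection is $M$, because $M/p$ has no $E$-torsion. By Lemma \ref{L1} (a), $s$ is integral.\qed

\section{Proof of Theorem \ref{T1}}\label{S6}

For a valuation ring $V$, let $\bar V$ be an extension of it to an algebraic closure of its fraction field. By \cite{dJ1}, Thm. 6.5 and the valuative criterion of properness, each finitely generated $O$-subalgebra of $V$ is contained in a subalgebra $Y\subset\bar V$ which is \'etale over an algebra
\begin{equation}\label{E3}
O_L[x_1,\ldots,x_m]/(x_1\cdots x_q-\pi_L),
\end{equation}
with $L/K$ finite and $\pi_L$ a uniformizer. We use the notation $A_N$ of Subsection \ref{SS33}.

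\subsection{Extending morphisms}

\begin{prop}\label{P3}
Let $Z\subset V$ be a finitely generated $O$-subalgebra and let $s$ be an \'etale section of an $F$-crystal on $Z_N$. Then $s$ is integral over $A_N$ for some good $A$ with $Z\subset A\subset V$.
\end{prop}

\pf We choose $Y\supset Z$ as above. By Lemma \ref{L2}, $s$ is integral over $Y_N$. We choose $A\supset Z$ and $A'\supset Y$ as in Lemma \ref{L6}. Then $s$ is integral over $A'_N$, hence over $A_N$ by Fact \ref{F2}.\qed

\subsection{An $F$-crystal on a ramified cover}

In this subsection and the next one, $A^0\subset V$ is a good $O$-subalgebra and $\mathbb L$ is a pointwise crystalline local system of rank $r$ on the generic fiber of $\Spf(\widehat{A^0_{N_0}})$. Its pullbacks are also denoted by $\mathbb L$.

\begin{prop}\label{P4}
There exist a good $O$-algebra $Z$ with $A^0\subset Z\subset\bar V$ and an integer $N\ge N_0$ such that $\mathbb L$ is the \'etale realization of an $F$-crystal on $Z_N$.
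\end{prop}

\pf We choose $Y\supset A^0$ \'etale over (\ref{E3}). By Fact \ref{F1} (c), $\mathbb L$ comes from an analytic $F$-crystal $\mathcal V$ on $Y_{N_0}$. Let $Y^{(l)}$ be obtained from $Y_{N_0}$ by formally adjoining $p^l$-th roots of the $x_i$ and of the coordinates $1+t_j/p^{N_0}$. It is finite free and syntomic over $Y_{N_0}$. The completed union $P$ of the $Y^{(l)}$ is perfectoid.

Let $C^+$ be the completion of $\bar V$. We define $P\to C^+$ by choosing roots of the $x_i$ in $\bar V$ and by sending all roots of the $1+t_j/p^{N_0}$ to $1$. Let $Q\to C^+/p=\bar V/p$ be given by Lemma \ref{L3} for $\mathcal V$. As $Q$ is finitely presented, it comes from a finitely presented $Y^{(l)}/p$-algebra $Q^{(l)}$.

By Proposition \ref{P1} there is a good $Z\subset\bar V$ that contains the image of $Y^{(l)}$ and such that $Q^{(l)}\to\bar V/p$ factors through a $Y^{(l)}/p$-algebra homomorphism $Q^{(l)}\to Z/p$. For large $N$, the binomial series for the $p^l$-th root of $1+t_j/p^{N_0}$ converges in $\widehat{Z_N}$ and is congruent to $1$ modulo $p$. We get a homomorphism $Y^{(l)}\to\widehat{Z_N}$ which extends the inclusion of $Y_{N_0}$, and whose reduction modulo $p$ extends to $Q^{(l)}$.

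Let $S$ be a quasiregular semiperfectoid quasisyntomic cover of $\widehat{Z_N}\,\widehat\otimes_{Y^{(l)}}P$. It is a quasisyntomic cover of $\widehat{Z_N}$. By Lemma \ref{L3}, $\mathcal V$ is free over the punctured spectrum of $\Delta_S$. Hence it is free over the punctured spectra of all prisms of the \v Cech nerve. As these prisms are transversal, the global sections of $\mathcal V$ form finite free modules with a descent datum and a Frobenius. They define an $F$-crystal on $Z_N$, and it has the same \'etale realization as $\mathcal V$.\qed

\subsection{Descent}

\begin{prop}\label{P5}
If $V$ is strictly henselian, then there exist a good $A$ with $A^0\subset A\subset V$ and an integer $N\ge N_0$ such that $\mathbb L$ is the \'etale realization of an $F$-crystal on $A_N$.
\end{prop}

\pf Let $\E$ be the $F$-crystal on $Z_N$ given by Proposition \ref{P4}. The ring $Z$ lies in the valuation ring $V'$ of a finite Galois extension of $\Frac(V)$. The Galois group $G$ preserves $V'$ and acts trivially on its residue field. We enlarge $Z$ inside $V'$ so that it is stable under $G$. From now on $Z$ is only required to be finitely generated.

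As $\mathbb L$ is defined over $A^0$, we have identifications $\mathbb L=\sigma^*\mathbb L$ for $\sigma\in G$. By Proposition \ref{P3} for $V'$, after enlarging $Z$ again they come from morphisms $g_\sigma:\E\to\sigma^*\E$ over $Z_N$.

\medskip\noindent
{\bf The fibers of the $g_\sigma$.} Let $w$ be a point of $Z_N$ and let $x$ be its restriction to $A^0_{N_0}$. Let $\E_x$ be the $F$-crystal attached to $\mathbb L_x$ by Fact \ref{F1} (a), over the ring of integers of the field generated by the image of $x$. Over a finite extension there is a unique isomorphism from $w^*\E$ to the pullback of $\E_x$ which is the identity on $\mathbb L_x$. Let
$$\theta_w:\E(\bar w)\to\E_x(W(\bar k))$$
be its value on $W(\bar k)$. The uniqueness has two consequences:

\medskip\noindent
{\bf (i)} $g_\sigma(\bar w)=\theta_{w\sigma}^{-1}\theta_w$ for $\sigma\in G$, where $w\sigma=w\circ\sigma$;

\smallskip\noindent
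{\bf (ii)} $\theta_{\tau w}=\theta_w$ if $\tau$ is in the inertia group of $K$ and $\tau\circ x=x$.

\medskip\noindent
Property (ii) is where we use that $\mathbb L_x$ is crystalline and not just potentially crystalline. Each $\bar k$-point of $Z_N$ lifts to a point, by flatness. So (i) gives $g_{\rho\sigma}(\bar w)=g_\sigma(\bar w\rho)g_\rho(\bar w)$ for all $\bar w$. In particular the stabilizer of $\bar w$ in $G$ acts on $\E(\bar w)$.

\medskip\noindent
{\bf The stabilizers act trivially.} Let $\sigma\in G$ have prime power order. Let $\Sigma_\sigma$ be its fixed locus in $\Spec(Z/\pi)$. It contains $\mathfrak p=Z\cap\mathfrak m_{V'}$. The fixed locus in $\Spec(Z_N/\pi)$ is $\Sigma_\sigma\times\mathbb A^n$. We evaluate $g_\sigma$ on the Witt vectors of the perfection of this scheme. We get an endomorphism that commutes with Frobenius. Its trace is invariant under Frobenius, hence is a locally constant function with values in $\mathbb Z_p$. An automorphism of finite order of $\E(\bar w)$ is trivial if its trace is $r$.

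Proposition \ref{P2} gives a point $w$ of $Z$ with $w\sigma=\tau w$ and $\bar w(\mathfrak p)=0$. We extend it by $t_j\mapsto0$. As $\sigma$ is trivial on $A^0_{N_0}$, we have $\tau\circ x=x$. By (i) and (ii), $g_\sigma(\bar w)$ is the identity. So the trace is $r$ over the connected component of $\Sigma_\sigma$ that contains $\mathfrak p$.

We choose $h\in Z\setminus\mathfrak p$ that vanishes on the other connected components of all the $\Sigma_\sigma$, and we invert the product of its conjugates. A finite group is generated by its elements of prime power order. So now the stabilizer of each $\bar k$-point $\bar w$ of $Z_N$ acts trivially on $\E(\bar w)$. Equivalently, $g_\sigma(\bar w)$ depends only on the pair $(\bar w,\bar w\sigma)$.

\medskip\noindent
{\bf The descent datum.} The ring $Z^G\subset V$ is finitely generated. We choose $A\supset Z^G$ and $A'\supset Z$ as in Lemma \ref{L6} for $V\subset V'$. The $O$-algebra $T=A'_N\otimes_{A_N}A'_N$ is good. Let $s$ be the \'etale section of $\textup{Hom}(p_1^*\E,p_2^*\E)$ over $T$ given by the descent datum of $\mathbb L$.

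A point $z$ of $T$ gives two points $w_1,w_2$ of $Z_N$ that agree on $Z_N^G$. So $w_2=w_1\sigma$ for some $\sigma\in G$, and
$$s[z]=\theta_{w_2}^{-1}\theta_{w_1}=g_\sigma(\bar w_1).$$
This depends only on $(\bar w_1,\bar w_2)$, hence only on $\bar z$. By Theorem \ref{T2}, $s$ is integral. The same holds for its inverse. The cocycle condition holds for the \'etale realizations, so it holds by Fact \ref{F2}. Therefore $\E$ descends from $A'_N$ to an $F$-crystal on $A_N$ whose \'etale realization is $\mathbb L$.\qed

\subsection{Gluing}

The \'etale realization of an $F$-crystal is pointwise crystalline by Fact \ref{F1} (a). It remains to show that the functor of Theorem \ref{T1} is faithful, full and essentially surjective.

Let $\X$ be a model and let $x\in X$. We pull back along the map $\iota$ of Lemma \ref{L7}. Over $A_N$, with $A$ and $N$ large, we have the following three statements:

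\medskip\noindent
{\bf (i)} an invariant section with zero \'etale realization is zero (Fact \ref{F2});

\smallskip\noindent
{\bf (ii)} a given \'etale section is integral (Proposition \ref{P3});

\smallskip\noindent
{\bf (iii)} a given pointwise crystalline local system comes from an $F$-crystal (Proposition \ref{P5}).

\medskip\noindent
By Lemma \ref{L7}, each of them then holds over some $R_i$. As $X$ is quasi-compact, each of them holds over a quasi-compact \'etale cover $\mathfrak U$ of some admissible blow up $\X'$ of $\X$. In case (i) this proves faithfulness.

Let $\mathfrak U_1\to\X'$ be \'etale and quasi-compact. Each admissible blow up of $\mathfrak U_1$ is dominated by the pullback of an admissible blow up of $\X'$. Indeed, by \cite{BoL}, Thm. 4.1 we can blow up $\X'$ so that the strict transform becomes flat over it. It is then a flat admissible blow up of the pullback of $\mathfrak U_1$, hence is isomorphic to this pullback.

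In case (ii), we apply faithfulness to the generic fiber of $\mathfrak U\times_{\X'}\mathfrak U$. By the previous paragraph, the two pullbacks of the integral section agree after blowing up $\X'$. So the section descends, and the functor is full. In case (iii), we apply fullness to the double product and faithfulness to the triple product. After blowing up $\X'$, the descent datum of the local system comes from a descent datum of the $F$-crystal. As $F$-crystals satisfy \'etale descent, the functor is essentially surjective.\qed

\section{Proof of Corollaries \ref{C1} and \ref{C2}}\label{S7}

In Corollary \ref{C1}, $\mathbb L$ is pointwise crystalline by Guo's purity theorem (\cite{G}, Thm. D). So Theorem \ref{T1} (a) applies, and we pass to a common blow up.\qed

We now prove Corollary \ref{C2}. There is a closed embedding of $\mathcal G$ into $H=\textup{GL}(\Lambda)$, with $\Lambda$ a finite free $\mathbb Z_p$-module, such that $\mathcal Q=H/\mathcal G$ is quasi-affine (\cite{PZ}, Cor. 11.7). We embed $\mathcal Q$ equivariantly as a locally closed subscheme of a finite free representation $\Lambda'$ of $H$. By Theorem \ref{T1} (a), the local system attached to $\mathbb P$ and $\Lambda$ comes from an $F$-crystal $\E$ on a model $\X$. Its frame torsor twists each representation $\Lambda''$ of $H$ into an $F$-crystal $\Lambda''(\E)$.

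The torsor $\mathbb P$ defines an \'etale section $s$ of $\Lambda'(\E)$. By Theorem \ref{T1} (b) we can assume that it is integral. The ideal of the closure of $\mathcal Q$ is generated by a finite $H$-stable submodule $\Lambda''$. Evaluation at $s$ is a morphism $\Lambda''(\E)\to\mathcal O$ whose \'etale realization is zero. By Theorem \ref{T1} (b) again, we can assume that it is zero. So $s$ takes values in the twist of the closure of $\mathcal Q$.

We check that $s$ takes values in the twist of $\mathcal Q$. For a prism $(B,I)$ it suffices to test this at the points of $V(p,I)$. So the condition defines an open subset of the special fiber of $\X$, and we need to show that it contains the closed points. Each of them lifts to a point $z$ with values in $\bar O$. It is thus enough to work over $\Ainf(O_C)$ at $z$.

The functor that sends a crystalline lattice to its vector bundle over the punctured spectrum of $\Ainf(O_C)$ is an exact tensor functor (\cite{Ki}, Thm. 1.2.1). So $\mathbb P_z$ gives a $\mathcal G$-torsor over the punctured spectrum. By Ansch\"utz's theorem \cite{A}, it extends to $\Spec(\Ainf(O_C))$. The frame torsor of $\E$ is induced by this extension, and $s$ is the corresponding section of the twist of $\mathcal Q$, since both statements hold over the punctured spectrum.

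Therefore $s$ is a reduction of the frame torsor of $\E$ to a $\mathcal G$-torsor $\mathcal P$. As $s$ is invariant, the Frobenius of $\E$ induces $\varphi^*\mathcal P[1/I]\to\mathcal P[1/I]$. The \'etale realization of $\mathcal P$ is $\mathbb P$ by construction.\qed

\end{document}
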